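# The volume spectrum of compact quotients of SO(n,1)

Claude

*Autonomous unpublished manuscript*

**Abstract.** For even $n$, the volumes of the compact quotients of the pseudo-Riemannian symmetric space $\mathrm{SO}(n,1)^\circ$ are integer multiples of one constant, by a theorem of Tholozan. We treat odd $n\ge3$. We show that rationality fails: a single closed manifold can carry arbitrarily many such structures with $\mathbb Q$-linearly independent volumes. We also show that the volumes are nevertheless bounded away from zero.

## 1. Introduction

The volumes of closed hyperbolic manifolds of a given dimension are bounded below, by the theorem of Kazhdan and Margulis [18]. In even dimensions they are moreover rationally related, by the Gauss–Bonnet formula. For compact quotients of a homogeneous space with noncompact isotropy, both properties become problems. Tholozan [29, 30] established them for a large class of spaces by identifying the volume with a characteristic number.

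Among the group manifolds of simple Lie groups of real rank one, his method leaves open one family, namely $\mathrm{SO}(n,1)^\circ$ with $n$ odd. This includes $\mathrm{PSL}_2(\mathbb C)$. We settle both problems for that family: the lower bound holds (Theorem 1.2), and rationality fails (Theorem 1.4).

### 1.1. Compact quotients

Let $G=\mathrm{SO}(n,1)^\circ$ be the group of orientation-preserving isometries of $\mathbf H^n$. The group $G\times G$ acts on $G$ by $(a,b)\cdot g=bga^{-1}$, preserving the Killing metric. A *compact quotient* is the quotient of $G$ by a torsion-free discrete subgroup of $G\times G$ that acts properly and cocompactly. We normalize Haar measure so that $\operatorname{vol}(G/\Gamma)=\operatorname{vol}(\Gamma\backslash\mathbf H^n)$ for lattices $\Gamma$.

Let $M=\Gamma\backslash\mathbf H^n$ be a closed oriented hyperbolic manifold, and let $\rho:\Gamma\to G$ be a representation. Its *volume* is
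$$\operatorname{Vol}(\rho)=\int_M\operatorname{Jac}f,$$
where $f:\mathbf H^n\to\mathbf H^n$ is any $\rho$-equivariant Lipschitz map. We call $\rho$ *contracting* if $f$ can be chosen with Lipschitz constant less than $1$.

**Theorem 1.1** (Kassel [17], Guéritaud–Kassel [15], Tholozan [29]).

1. *Up to exchanging the two factors, the subgroups defining compact quotients are exactly the graphs $\{(\gamma,\rho(\gamma))\}$ of contracting representations of torsion-free uniform lattices $\Gamma\subset G$.*
2. *The corresponding quotient $Q(\Gamma,\rho)$ satisfies*
$$\operatorname{vol}Q(\Gamma,\rho)=\operatorname{vol}(M)+(-1)^n\operatorname{Vol}(\rho).\tag{1.1}$$

For even $n$, both terms in (1.1) are Euler numbers times $\pm\frac12\operatorname{vol}(S^n)$. For odd $n$ they are not characteristic numbers.

### 1.2. A lower bound

**Theorem 1.2.** *For every $n\ge3$ there is $c_n>0$ such that every compact quotient of $\mathrm{SO}(n,1)^\circ$ has volume at least $c_n$.*

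**Remark 1.3.** Torsion must be excluded. A finite cyclic group $C\subset G$ acts freely on $G/\Gamma$, and the quotient has volume $\operatorname{vol}(M)/|C|$.

### 1.3. Rationally independent volumes

A lattice in $G$ is *arithmetic of simplest type* if it is commensurable with the integral orthogonal group of a quadratic form over a totally real field, of signature $(n,1)$ at one place and definite at the others. Uniform lattices of this type exist for all $n$.

**Theorem 1.4.** *Let $n\ge3$ be odd, let $\Gamma_0\subset G$ be a torsion-free uniform arithmetic lattice of simplest type, and let $N\ge1$. There are a subgroup $\Gamma\subset\Gamma_0$ of finite index and contracting representations $\rho_1,\dots,\rho_N$ of $\Gamma$ such that:*

1. *each $Q(\Gamma,\rho_i)$ is diffeomorphic to $G/\Gamma$;*
2. *the volumes of the $Q(\Gamma,\rho_i)$ are linearly independent over $\mathbb Q$.*

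In particular the volume is not a topological invariant, even up to a rational factor. Contracting representations of nonzero volume were constructed by Salein [27] for $n=2$, and by Lakeland and Leininger [22] for $n=3,4$.

### 1.4. Methods

For Theorem 1.2 we show that a $1$-Lipschitz map of nearly maximal volume defines a second hyperbolic structure on the thick part of $M$, and we extend this structure over the Margulis tubes. Gap theorems that assume a bound on the diameter were proved by Bessières, Besson, Courtois and Gallot [3]. We use the correspondence between locally convex hypersurfaces and flat conformal structures, as in Kulkarni–Pinkall [20].

Theorem 1.4 has three ingredients.

- We map arithmetic manifolds, with small Lipschitz constant, onto Gaifullin's universal realisator of homology classes (Sect. 3). Gaifullin [11] dominated it by hyperbolic manifolds for $n\le4$; see also Sun [28] for $n=3$. Our map is a variant of the map to a torus used by Charney and Davis [7].
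- We identify the volumes of certain homology classes with regulators (Sect. 4). This rests on the theorem of Borel and Yang [6], used as in Emery [8] and Emery–Mila [9, Sect. 3.4], and on Goncharov's use of half-spin representations [13].
- We show that polylogarithms at roots of unity span a $\mathbb Q$-vector space of infinite dimension (Sect. 5). The proof is by Schneider's method, with Laurent's interpolation determinants [23] and a zero estimate in the style of Shidlovsky's lemma. For the related spans of Hurwitz zeta values see Lai–Li [21] and the recent preprint [31]. We use no result from these two papers.

### 1.5. Final remarks

We do not decide whether the volumes of hyperbolic $n$-manifolds themselves are rationally related. Our constant $c_n$ is not explicit. The analogue of Wang's finiteness theorem also remains to be studied.

**Question 1.5.** For $n\ge4$, do the compact quotients of bounded volume fall into finitely many diffeomorphism types?

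## 2. The lower bound

This section proves the following statement.

**Proposition 2.1.** *For $n\ge3$ there is $c_n>0$ with the following property. Let $M=\Gamma\backslash\mathbf H^n$ be closed and oriented. Suppose that $\rho:\Gamma\to G$ admits an equivariant $1$-Lipschitz map $f$, and that $\operatorname{Vol}(\rho)>\operatorname{vol}(M)-c_n$. Then $\rho$ is conjugate in $\operatorname{Isom}(\mathbf H^n)$ to the inclusion.*

Theorem 1.2 follows. A contracting representation shortens all translation lengths, so it is not conjugate to the inclusion. Applying the proposition to $\rho$ and to its conjugate by a reflection gives $|\operatorname{Vol}(\rho)|\le\operatorname{vol}(M)-c_n$, and we conclude by (1.1).

### 2.1. Tubes

Let $\mu_n$ be a Margulis constant. Thus two nontrivial elements of $\Gamma$ that move a common point by less than $\mu_n$ have the same axis.

Choose $\varepsilon=\varepsilon(n)>0$ so that whenever $g\in G$ and $d(x,gx)\le\varepsilon$, some positive power of $g$ moves every point of $B(x,n+4)$ by less than $\mu_n$. This is possible because $g$ is close to the stabilizer of $x$, and every element of that compact group has a power of bounded exponent close to the identity.

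For a primitive $\gamma\in\Gamma$ of translation length $\ell(\gamma)\le\varepsilon$, put
$$T_\gamma=\bigcup_{k\ge1}\{x: d(x,\gamma^kx)\le\varepsilon\}.$$
This is a union of convex sets containing the axis, and it is compact modulo $\gamma$. By thinness of triangles and Carathéodory's theorem, its convex hull lies within distance $n$ of it. By the choice of $\varepsilon$, the $3$-neighbourhoods of hulls with distinct axes are disjoint.

We choose, $\Gamma$-equivariantly, closed convex sets $C_\gamma$ between the $1$-neighbourhoods and the $3$-neighbourhoods of these hulls, with smooth boundaries $S_\gamma$ whose principal curvatures are at least $1/2$.

- For $n=3$, the set $T_\gamma$ is a round tube and we take its $2$-neighbourhood. The principal curvatures then lie in $[1/2,2]$.
- For $n\ge4$, let $u=\sinh d$, where $d$ is the distance to the hull. Outside the hull, $|\nabla u|=\cosh d$ and $\nabla^2u\ge u\,\mathrm{Id}$ in the barrier sense. Smoothing by convolution [14] preserves these bounds up to an arbitrarily small error. We take the level set at height $\sinh2$ of the smoothed function.

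Each $S_\gamma$ is diffeomorphic to $S^{n-2}\times\mathbb R$. Let $X$ be the complement of the interiors of the $C_\gamma$. Every nontrivial element of $\Gamma$ moves every point of $X$ by more than $\varepsilon$.

### 2.2. The thick part

**Lemma 2.2.** *Let $\eta>0$. If $c_n$ is small enough in terms of $n$ and $\eta$, there is a smooth $\rho$-equivariant map $F:\mathbf H^n\to\mathbf H^n$ with the following property. For each $x\in X$ there is $g\in G$ such that $g^{-1}F$ is $\eta$-close to the identity in the $C^2$ topology on $B(x,1)$.*

*Proof.* For $x\in X$, the projection $B(x,3)\to M$ has multiplicity at most some $b=b(n)$. Since $\operatorname{Jac}f\le1$, we have
$$\int_{B(x,3)}(1-\operatorname{Jac}f)\le b\,c_n.$$
Consider a sequence of $1$-Lipschitz maps of this ball for which the integral tends to zero. After composing with isometries, a subsequence converges uniformly. By weak continuity of Jacobians, the limit has Jacobian $1$ almost everywhere. Being $1$-Lipschitz, its differential is almost everywhere an orientation-preserving linear isometry. By Liouville's theorem [26], the limit is the restriction of an element of $G$.

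Hence, for small $c_n$, the map $f$ is uniformly close on $B(x,2)$ to an element of $G$.

Now use the hyperboloid model. Fix a smooth nonnegative radial kernel $\phi\neq0$ supported in radius $1$. Let $F(x)$ be the point of $\mathbf H^n$ proportional to
$$\int\phi(d(x,y))f(y)\,dy.$$
This operation commutes with isometries and leaves isometries unchanged. It is continuous from the $C^0$ topology on $B(x,2)$ to the $C^2$ topology on $B(x,1)$. ∎

We fix $\eta$ small, depending only on $n$. Then $F$ is an immersion near $X$, so it defines a hyperbolic structure on $\Gamma\backslash X$ with holonomy $\rho$. Up to a positive scalar factor, the second fundamental form of $S_\gamma$ changes by $O(\eta)$. Thus $F|_{S_\gamma}$ is still locally strictly convex. We call the side corresponding to $X$ the *outer* side.

### 2.3. The Gauss map

Fix $\gamma$ and write $S=S_\gamma$. For $s\in S$, let $\nu(s)\in\partial\mathbf H^n$ be the endpoint of the outer normal ray at $F(s)$. The map $\nu$ is an equivariant local diffeomorphism. It pulls back the conformal structure of $\partial\mathbf H^n$ to the class of $|(\mathrm{Id}+\mathsf B)\,\cdot\,|^2$, where $\mathsf B$ is the shape operator of $F|_S$ and the norm is the induced one.

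**Lemma 2.3.** *The isometry $\rho(\gamma)$ is loxodromic, and $\nu$ is a diffeomorphism onto the complement of its two fixed points.*

*Proof.* Suppose first that $n\ge4$. Then $\nu$ is the developing map of a flat conformal structure on $S/\langle\gamma\rangle$, a closed manifold with fundamental group $\mathbb Z$.

Kuiper's theorem [19] (see also [12]) says that a closed conformally flat manifold of dimension at least $3$ with infinite abelian fundamental group develops diffeomorphically onto the complement of one or two points. As $S\cong S^{n-2}\times\mathbb R$, there are two. The isometry $\rho(\gamma)$ preserves each end of their complement and acts on it properly and cocompactly. It is therefore loxodromic.

Now let $n=3$. Give $S$ the complex structure pulled back by $\nu$. Since $S/\langle\gamma\rangle$ is a torus, we may identify $S$ with $\mathbb C^\times$ so that $\gamma$ acts by $z\mapsto az$ with $|a|>1$.

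The Schwarzian derivative of $\nu$ descends to the torus, so it is a constant multiple of $dz^2/z^2$. As $\nu$ is single valued, it is a Möbius transform of $z^k$ for an integer $k\ge1$. Hence $\rho(\gamma)$ is loxodromic with translation length $k\log|a|$. Since $f$ is $1$-Lipschitz,
$$k\log|a|\le\ell(\gamma).$$

The meridian of the torus has extremal length $2\pi/\log|a|$. For the structure given by the Gauss map of the original inclusion $S\subset\mathbf H^3$, it has extremal length $2\pi/\ell(\gamma)$. For small $\eta$, the identity between the two structures is $\frac32$-quasiconformal. Therefore $\log|a|\ge\frac23\ell(\gamma)$, which forces $k=1$. ∎

### 2.4. Filling the tubes

**Lemma 2.4.** *Let $A$ be the axis of $\rho(\gamma)$. Then $F$ embeds $S$ as a hypersurface that avoids $A$ and meets each ray normal to $A$ exactly once. These rays cross it transversally towards the outer side.*

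*Proof.* The outer normal exponential map gives $E=S\times[0,\infty)$ a hyperbolic metric, which is complete as a metric space. The second coordinate $t$ is a convex function with strictly convex level sets.

Consider a geodesic starting at $(s,0)$ in a direction that is tangent or outward. It remains in $E$, and $t$ eventually grows linearly along it. Its projection to $S$ has speed at most $1/\cosh t$, so it converges to a point $s'$. Its image in $\mathbf H^n$ therefore ends at $\nu(s')$.

Thus the closed disc at infinity on the outer side of the tangent hyperplane at $F(s)$ lies in $\nu(S)$. By Lemma 2.3, the axis $A$ lies strictly on the inner side. The normal ray from $A$ through $F(s)$ consequently crosses the tangent hyperplane transversally and outwards.

Let $\pi(s)$ be the endpoint of this ray. Then $\pi:S\to\nu(S)$ is an equivariant local diffeomorphism, hence a covering by cocompactness. Interpolating between the radial and normal directions gives a homotopy from $\pi$ to $\nu$ inside $\nu(S)$. So $\pi$ is a diffeomorphism. ∎

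*Proof of Proposition 2.1.* By Lemma 2.4, the hypersurface $F(S_\gamma)$ bounds a $\rho(\gamma)$-invariant tube $C'_\gamma\cong D^{n-1}\times\mathbb R$. Glue $C'_\gamma/\langle\rho(\gamma)\rangle$ by $F$ to the corresponding boundary component of $\Gamma\backslash X$, taken with its new metric. The result is a closed hyperbolic manifold $M'$.

Both $C_\gamma$ and $C'_\gamma$ are simply connected. Van Kampen's theorem therefore identifies $\pi_1M'$ with $\Gamma$, and the holonomy of $M'$ with $\rho$. Mostow rigidity finishes the proof. ∎

## 3. Contracting representations

In this section we deduce Theorem 1.4 from two propositions and prove the first. The second is proved in Sects. 4 and 5.

### 3.1. Realizing homology classes

Let $K$ be the barycentric subdivision of the boundary of the $n$-simplex, with vertices $1,\dots,u$. It is a flag complex. Put
$$\mathcal R=\bigl\{x\in[-1,1]^u:\ \{b:|x_b|<1\}\text{ is empty or spans a simplex of }K\bigr\},$$
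with its path metric. This is a closed connected orientable $n$-manifold, and a finite cover of the Tomei manifold.

Gaifullin's theorem [10, 11] then gives the following. Every integral homology class of degree $n$, in any space, has a nonzero multiple that is the image of the fundamental class of a finite cover of $\mathcal R$.

**Proposition 3.1.** *Let $\Gamma_0$ be as in Theorem 1.4 and let $\delta>0$. Some connected finite cover of $\Gamma_0\backslash\mathbf H^n$ admits a $\delta$-Lipschitz map to $\mathcal R$ of degree $\pm1$.*

Write $G^{\mathrm d}$ for $G$ with the discrete topology. The volume form of $\mathbf H^n$ defines a homomorphism
$$v:H_n(G^{\mathrm d};\mathbb Q)\to\mathbb R,\qquad v(\rho_*[M])=\operatorname{Vol}(\rho).$$
Let $\mathcal B$ be the total space of the universal flat principal $G$-bundle over $BG^{\mathrm d}$. A map to $\mathcal B$ determines a flat $G$-bundle that is topologically trivial.

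**Proposition 3.2.** *For odd $n\ge3$, the image of $H_n(\mathcal B;\mathbb Q)$ under $v$ has infinite dimension over $\mathbb Q$.*

### 3.2. Proof of Theorem 1.4

By Proposition 3.2 and Gaifullin's theorem, there are $N+1$ maps from connected finite covers of $\mathcal R$ to $\mathcal B$ with linearly independent volumes. Passing to a common cover $\mathcal R'$ multiplies these volumes by nonzero integers. We obtain representations $\sigma_i:\pi_1\mathcal R'\to G$ with topologically trivial bundles and linearly independent volumes $v_i$.

Choose equivariant maps from the universal cover of $\mathcal R'$ to $\mathbf H^n$, with a common Lipschitz constant $C$. Apply Proposition 3.1 with $\delta=1/(2C)$ and pull back the cover $\mathcal R'$. The pullback is connected, since a map of degree $\pm1$ is surjective on fundamental groups. We get a $\delta$-Lipschitz map
$$\varphi:M=\Gamma\backslash\mathbf H^n\to\mathcal R'$$
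of degree $\pm1$.

The representations $\rho_i=\sigma_i\varphi_*$ are contracting. By (1.1), their quotients have volumes $\operatorname{vol}(M)\mp v_i$. These $N+1$ numbers span a space of dimension at least $N$, so $N$ of them are independent.

For the diffeomorphism type we use the fibration of [15]. Let $\rho=\rho_i$, and smooth its equivariant map to obtain a smooth contraction $f$. The manifold
$$Z=\{(x,g)\in\mathbf H^n\times G:\ gx=f(x)\}$$
projects diffeomorphically onto $G$, by the contraction principle and the implicit function theorem. Hence $Q(\Gamma,\rho)\cong\Gamma\backslash Z$.

The latter is the bundle over $M$ of orientation-preserving linear isometries from $TM$ to $f^*T\mathbf H^n$. The bundle $f^*T\mathbf H^n$ is associated with the $\mathrm{SO}(n)$-reduction of the flat bundle, so it is trivial. Thus $Q(\Gamma,\rho)$ is diffeomorphic to the oriented frame bundle $G/\Gamma$. ∎

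### 3.3. Separability

Quasiconvex subgroups of $\Gamma_0$ are separable, by Bergeron, Haglund and Wise [2]. By Minasyan [24], products of two such subgroups are then closed in the profinite topology.

**Lemma 3.3.** *Let $\Gamma\subset\Gamma_0$ have finite index. Let $A,A'\subset\Gamma$ be subgroups acting cocompactly on closed convex sets $Y,Y'$, and let $D\ge0$. There is a normal subgroup $\Lambda\subset\Gamma$ of finite index such that*
$$g\in A\Lambda,\quad d(Y,gY')\le D\quad\Longrightarrow\quad g\in AA'.$$

*Proof.* The elements $g$ with $d(Y,gY')\le D$ form finitely many double cosets $Ag_iA'$. Choose $\Lambda$ so that $\Lambda AA'$ contains none of those $g_i$ which lie outside $AA'$. ∎

### 3.4. Proof of Proposition 3.1

Fix $L>\sqrt u/\delta$ and a point $o\in\mathbf H^n$. Identify the sphere of directions at $o$ with $|K|$, and let $\pi:\mathbf H^n\setminus\{o\}\to|K|$ be the radial projection.

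*Step 1: a coloured polytope.* Rational hyperplanes are dense, and their stabilizers in $\Gamma_0$ act cocompactly on them. Choose a compact polytope $P$ around $o$ bounded by rational hyperplanes $H_i$. Take them so far from $o$ that the closed $L$-neighbourhood of each $H_i$ avoids $o$ and projects into the open star of a vertex $b(i)$ of $K$.

If $b(i)$ and $b(j)$ are distinct and nonadjacent, their open stars are disjoint, so $d(H_i,H_j)>2L$. By Lemma 3.3 there is a subgroup $\Gamma$ of finite index all of whose elements $g$ satisfy:

- (a) if $d(P,gH_i)\le L$ then $gH_i=H_i$, and if $gP$ meets $P$ then $g=1$;
- (b) if $b(i)$ and $b(j)$ are distinct and nonadjacent, then $d(H_i,gH_j)>2L$.

Let $\mathcal H_b$ be the locally finite union of the $\Gamma$-translates of the $H_i$ with $b(i)=b$. These sets remain fixed from now on. Let $U_b$ be the component of $\mathbf H^n\setminus\mathcal H_b$ containing $o$, and put
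$$X_b=\bigcap_{c>b}U_c.$$
Thus $X_0=\operatorname{int}P$ and $X_u=\mathbf H^n$.

Each $U_b$ and each $X_b$ is a component of the complement of an invariant locally finite family of hyperplanes. So it is convex, its translates are equal or disjoint, and its stabilizer acts cocompactly on its closure.

*Step 2: isolating the polytope.* We construct subgroups $\Gamma=\Delta_0\supset\dots\supset\Delta_u$ of finite index with
$$X_b\cap\Delta_bU_1\cap\dots\cap\Delta_bU_b\ \subset\ \Delta_bX_0.\tag{3.1}$$
For $b=0$ there is nothing to prove. Given $\Delta_{b-1}$, let $A$ and $A'$ be the stabilizers of $X_b$ and $U_b$ in it. Lemma 3.3, applied to their closures, gives a subgroup $\Delta_b=A\Lambda$ with
$$X_b\cap\Delta_bU_b=A(X_b\cap U_b)=AX_{b-1}.$$

A point on the left of (3.1) is therefore $ax$, with $a\in A$ and $x\in X_{b-1}$. Moreover $x\in\Delta_{b-1}U_c$ for all $c<b$. By induction, $x\in gX_0$ for some $g\in\Delta_{b-1}$. Then $gX_b$ meets $X_b$, so $g\in A$. This proves (3.1).

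With $\Delta=\Delta_u$ we obtain
$$\bigcap_b\Delta U_b=\Delta\operatorname{int}P.\tag{3.2}$$

*Step 3: the map.* Define
$$x_b(p)=\pm\min\bigl(1,\,d(p,\mathcal H_b)/L\bigr),$$
with sign $+$ on $\Delta U_b$ and sign $-$ elsewhere. Each $x_b$ is $\Delta$-invariant and $(1/L)$-Lipschitz. By (b) and the flag condition, $(x_b)_b$ takes its values in $\mathcal R$. It defines a $\delta$-Lipschitz map $\varphi:\Delta\backslash\mathbf H^n\to\mathcal R$.

The set $\mathcal R_+=\mathcal R\cap[0,1]^u$ is a ball, namely the cone from $(1,\dots,1)$ over its boundary. That boundary is identified with $|K|$ by taking barycentric coordinates proportional to $1-x_b$. By (a) and (3.2), the preimage of the interior of $\mathcal R_+$ is a single copy of $\operatorname{int}P$. So $\deg\varphi$ is the degree of $\varphi:\partial P\to|K|$.

If $p\in\partial P$ and $x_b(p)<1$, then (a) shows that $\pi(p)$ lies in the open star of $b$. Hence $\varphi(p)$ lies in the smallest closed simplex containing $\pi(p)$. It follows that $\varphi|_{\partial P}$ is homotopic to the homeomorphism $\pi|_{\partial P}$, and $\deg\varphi=\pm1$. ∎

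## 4. Homology and regulators

Here we reduce Proposition 3.2 to a statement about polylogarithms. Write $n=2m-1$, with $m\ge2$, and $\operatorname{Li}_m(z)=\sum_{k\ge1}z^k/k^m$.

**Proposition 4.1.** *The numbers $\operatorname{Li}_m(\omega)$, where $\omega$ runs over the roots of unity, span a $\mathbb Q$-vector space of infinite dimension.*

The proof is given in Sect. 5. Let $\operatorname{Cl}_m$ denote the real part of $\operatorname{Li}_m$ for odd $m$, and the imaginary part for even $m$. At a root of unity the other part is a rational multiple of $\pi^m$, by the Fourier expansion of the Bernoulli polynomials. So the proposition holds equally for the numbers $\operatorname{Cl}_m(\omega)$, and Proposition 3.2 follows from the next two lemmas.

### 4.1. Cyclotomic classes

**Lemma 4.2.** *There is $\kappa_m\ne0$ such that $\kappa_m\operatorname{Cl}_m(\omega)\in v(H_n(G^{\mathrm d};\mathbb Q))$ for every root of unity $\omega\ne1$.*

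*Proof.* Let $E\subset\mathbb C$ be a nonreal cyclotomic field containing $\omega$. Let $k$ be its maximal real subfield, of degree $d$. Consider the orthogonal sum of a hyperbolic plane and $m-1$ copies of the norm form of $E/k$. This form has signature $(n,1)$ at every real place $\sigma$ of $k$, and it splits over $E$. Let $\mathbf G$ be its spin group.

By Borel and Yang [6], restriction is an isomorphism from the continuous cohomology of $\mathbf G(k\otimes\mathbb R)$ to $H^*(\mathbf G(k);\mathbb R)$. (For $m=2$, apply their theorem to $\mathrm{SL}_2$ over $E$.) The compact dual is $(S^n)^d$. So the volumes at the real places give an isomorphism
$$(v_\sigma)_\sigma:H_n(\mathbf G(k);\mathbb R)\xrightarrow{\ \sim\ }\mathbb R^d.\tag{4.1}$$
Extend each $\sigma$ to $E$, extending the inclusion by the inclusion. By Borel [4, 5], the regulators give an isomorphism
$$(r_\sigma)_\sigma:K_n(E)\otimes\mathbb R\xrightarrow{\ \sim\ }\mathbb R^d.\tag{4.2}$$

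A half-spin representation of $\mathbf G$ is defined over $E$. Together with the projection onto indecomposable classes, it gives a map
$$\alpha:H_n(\mathbf G(k);\mathbb Q)\to H_n(\mathrm{SL}(E);\mathbb Q)\to K_n(E)\otimes\mathbb Q.$$
The Borel class vanishes on decomposables. Its pullback under a half-spin representation of $\mathrm{Spin}(n,1)$ is $\pm c$ times the volume class, with $c\neq0$ depending only on $n$; see [13]. Indeed, the induced map of compact duals is the Clifford clutching map, which generates $\pi_n(\mathrm{SU})$.

Thus $r_\sigma\alpha=\pm c\,v_\sigma$. By (4.1) and (4.2), $\alpha$ is an isomorphism.

Finally, by Beilinson's theorem [1] (see also [16, 25]), $K_n(E)\otimes\mathbb Q$ contains an element whose regulator at the inclusion is $\operatorname{Cl}_m(\omega)$ times a nonzero constant depending only on $m$. Its preimage under $\alpha$ gives the required class. ∎

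### 4.2. Trivializing the bundle

**Lemma 4.3.** *For odd $n$, the map $H_n(\mathcal B;\mathbb Q)\to H_n(G^{\mathrm d};\mathbb Q)$ is surjective.*

*Proof.* Up to homotopy, $\mathcal B$ is the frame bundle of an oriented vector bundle $\xi$ of rank $n$ such that $\xi\oplus\mathbb R$ is flat. The rational Pontryagin classes of $\xi$ therefore vanish.

For odd $n$, these classes are the transgressions of the generators of $H^*(\mathrm{SO}(n);\mathbb Q)$. So the rational Serre spectral sequence of $\mathcal B\to BG^{\mathrm d}$ degenerates. ∎

## 5. Polylogarithms at roots of unity

It remains to prove Proposition 4.1. Suppose, for a contradiction, that $1$ and all the $\operatorname{Li}_m(\omega)$ lie in a $\mathbb Q$-subspace $V\subset\mathbb C$ of finite dimension $r$.

### 5.1. Auxiliary functions

Let $t$ be a large integer and put $p=4t$. Let $S$ be the set of rationals in $(0,1]$ with denominator at most $2^t$, so that $4^t\ll|S|\le4^t$. For $0\le i<p$ and $I\subset\{0,\dots,p-1\}$, set
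$$h_i(x)=\sum_{k\ge0}(x+i/p+k)^{-m},\qquad g_I=\prod_{i\in I}h_i.$$
The shift $\tau F(x)=F(x+1)$ satisfies
$$\tau h_i=h_i-(x+i/p)^{-m}.\tag{5.1}$$

For integers $1\le a\le w$ we have
$$\sum_{k\ge0}(a/w+k)^{-m}=w^{m-1}\sum_{\omega^w=1}\omega^{-a}\operatorname{Li}_m(\omega).$$
So if $s\in S$ has denominator $q$, each $h_i(s)$ lies in $\mathbb Q(e^{2\pi\sqrt{-1}/(pq)})\cdot V$. Consequently the $2^p$ numbers $g_I(s)$ span a $\mathbb Q$-vector space of dimension at most
$$R=p\,2^t(p+1)^r.\tag{5.2}$$

**Lemma 5.1.** *The functions $g_I$ are linearly independent over $\mathbb Q(x)$.*

*Proof.* Take a nontrivial relation $\sum c_Ig_I=0$ of least degree $e=\max\{|I|:c_I\ne0\}$, with the fewest terms of that degree. Normalize it so that $c_{I_0}=1$ for some $I_0$ with $|I_0|=e$. Subtracting the relation from its shift gives a smaller relation, which must be trivial.

The coefficients of degree $e$ are therefore periodic, hence constant. For $i_0\in I_0$ and $J=I_0\setminus\{i_0\}$, the coefficient of $g_J$ gives
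$$c_J(x+1)-c_J(x)=\sum_{i\notin J}c_{J\cup\{i\}}(x+i/p)^{-m}.$$
In the partial fraction expansion, add up the coefficients of $(x-a)^{-m}$ over $a\in-i_0/p+\mathbb Z$. The result is $0$ on the left and $1$ on the right. ∎

### 5.2. A zero estimate

Let $\mathcal E=\bigoplus_I\mathbb Q(x)g_I$. An element is *regular* at a rational $y>0$ if its coordinates have no pole at $y$. For a nonzero $\tau$-stable $\mathbb Q(x)$-subspace $\mathcal F\subset\mathcal E$, let $V_y(\mathcal F)$ be the $\mathbb Q$-vector space of values at $y$ of its elements regular at $y$.

By (5.1), the matrix of $\tau$ is unipotent and has no positive poles. Hence $V_{y+1}(\mathcal F)=V_y(\mathcal F)$.

The elements of $\mathcal F$ with polynomial coordinates form a direct summand of $\bigoplus\mathbb Q[x]g_I$. We call a $\mathbb Q[x]$-basis of this summand a *polynomial basis* of $\mathcal F$. An element of $\mathcal F$ regular at $y$ has coefficients regular at $y$ in such a basis. So the values of a polynomial basis span $V_y(\mathcal F)$.

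This space is nonzero. Indeed, by Carlson's theorem, a nonzero holomorphic function of polynomial growth on a right half-plane cannot vanish on $y+\mathbb N$.

Define
$$\mu(\mathcal F)=\frac1{\dim\mathcal F}\sum_{s\in S}\dim_{\mathbb Q}V_s(\mathcal F)>0.$$
It takes finitely many values. Fix $\mathcal F$ for which $\mu=\mu(\mathcal F)$ is minimal. By (5.2), for large $t$,
$$\mu\le\mu(\mathcal E)\le4^tR/2^p\le1.$$
Fix a polynomial basis $F_1,\dots,F_d$ of $\mathcal F$, and put
$$X_N=\{s+j:\ s\in S,\ j\in\mathbb Z,\ N\le j<2N\}.$$

**Lemma 5.2.** *There is a constant $c$, independent of $L$ and $N$, with the following property. If $F=\sum P_iF_i\ne0$ vanishes on $X_N$, where the $P_i\in\mathbb Q[x]$ have degree less than $L$, then $\mu N\le L+c$.*

*Proof.* The shifts of $F$ span a $\tau$-stable space $\mathcal F'$ with basis $F,\tau F,\dots,\tau^{e-1}F$, where $e\le d$. Let $G_1,\dots,G_e$ be a polynomial basis of $\mathcal F'$, and write $\tau^kF=\sum_lB_{kl}G_l$. The matrix $B$ has no positive poles, and $\det B\ne0$.

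Let $y=s+j$ with $N\le j\le2N-e$. The rational matrix $B(y)$ annihilates the vector $(G_l(y))_l$, whose entries span $V_s(\mathcal F')$. So its corank, and hence the order of $\det B$ at $y$, is at least $\dim V_s(\mathcal F')$. By minimality of $\mu$, the function $\det B$ has at least $(N-e+1)e\mu$ positive zeros, counted with multiplicity.

Now take a nonzero coordinate of
$$F\wedge\dots\wedge\tau^{e-1}F=\det B\cdot G_1\wedge\dots\wedge G_e$$
in the basis formed from the $g_I$. By the right side, it is $\det B$ times a polynomial, so it has all those zeros. By the left side and (5.1), it is a rational function whose numerator has degree at most $eL$ plus a constant. Comparing the two counts proves the lemma. ∎

### 5.3. The determinant

From now on $t$ is fixed and $N\to\infty$. Constants in $O(\cdot)$ depend only on $m$, for $N$ sufficiently large. Constants in $O_t(\cdot)$ may depend on all the fixed data.

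Put $L=\lfloor\mu N-c\rfloor-1$, where we may assume $c\ge0$, so that $L\le N$. Choose a $\mathbb Q$-basis of each $V_s(\mathcal F)$. Form the rational matrix whose rows correspond to the $dL$ functions
$$\binom xlF_i(x),\qquad 0\le l<L,\quad1\le i\le d,$$
and whose columns list the coordinates of their values at the points of $X_N$.

By Lemma 5.2 the rows are independent. There are $d\mu N=dL+O_t(1)$ columns. So there is a nonzero maximal minor $\Delta$ which uses all the columns of $J$ points of $X_N$, where
$$J=|S|N-O_t(1),\qquad dL\le R|S|N.$$

**Lemma 5.3.** *Each column has entries of size $e^{O(N)}$, with a common denominator at most $e^{O(t^2N)}$.*

*Proof.* Consider the point $y=s+j$, where $s$ has denominator $q$. By (5.1), $g_I(y)$ is a linear combination of the fixed numbers $g_{I'}(s)$. Up to sign, its coefficients are products, over distinct $i$, of the sums
$$\sum_{k<j}(s+i/p+k)^{-m}.\tag{5.3}$$
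These sums are $O_t(1)$.

Write $s+i/p=a/w$ in lowest terms, so that $0<a<2w$ and $w\le p2^t$. Put
$$T=2N,\qquad \Pi=\prod_{k<T}(a+kw),\qquad d_T=\operatorname{lcm}(1,\dots,T)\le3^T.$$
For a prime power $\lambda$ coprime to $w$, at least $\lfloor T/\lambda\rfloor$ factors of $\Pi$ are divisible by $\lambda$. Counting prime powers below and above $T$ separately, we find that $\operatorname{lcm}_{k<T}(a+kw)$ divides the integer
$$d_T\,w^T\,\Pi/T!\ \le\ 3^Tw^{2T}(T+1).$$
So (5.3) has denominator $e^{O(tN)}$. The products of these sums have a common denominator $e^{O(t^2N)}$.

Next, $q^{2l}\binom yl$ is an integer, and $|\binom xl|\le2^{|x|+l+1}$ for all complex $x$.

Finally, extend the coordinate functionals of $V_s(\mathcal F)$ linearly to $V_s(\mathcal E)$. Their values on the $g_{I'}(s)$, and the polynomial coordinates of the $F_i$, contribute a factor $N^{O_t(1)}$ to the size and a factor $O_t(1)$ to the denominator. ∎

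*Proof of Proposition 4.1.* Since $\Delta$ is a nonzero rational number, Lemma 5.3 gives
$$\log|\Delta|\ge-O(t^2R|S|N^2).\tag{5.4}$$

For the upper bound, consider the $J$ points $y_1,\dots,y_J$ all of whose columns occur in $\Delta$. At each of them, a real column operation replaces one coordinate column by the column of actual values. This multiplies $\Delta$ by one of the chosen basis elements. Altogether, $\log|\Delta|$ changes by $O_t(N)$.

Expand the new determinant along these $J$ columns. Each minor in them is the value at $z=1$ of a function
$$\det\Bigl(\Phi_a\bigl(\tfrac32N+z(y_b-\tfrac32N)\bigr)\Bigr)_{1\le a,b\le J},$$
where the $\Phi_a$ are row functions. By Taylor expansion, this function vanishes at $z=0$ to order at least $J(J-1)/2$.

For $|z|\le2$, the arguments lie in the disc $|x-\frac32N|\le N$. There the $\Phi_a$ are holomorphic and bounded by $e^{O(N)}$. By the Schwarz lemma, each such minor is at most
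$$2^{-J(J-1)/2}\,J!\,e^{O(NJ)}.$$
Bounding the complementary minors by Lemma 5.3, we obtain
$$\log|\Delta|\le-\tfrac12(\log2)\,|S|^2N^2+O(R|S|N^2).\tag{5.5}$$

Together, (5.4) and (5.5) give $|S|=O(t^2R)$. But $|S|\gg4^t$, while $R=4t\,2^t(4t+1)^r$. This is impossible for large $t$. ∎

## References

1. A. Beilinson, *Higher regulators and values of L-functions*, J. Soviet Math. 30 (1985).
2. N. Bergeron, F. Haglund, D. Wise, *Hyperplane sections in arithmetic hyperbolic manifolds*, J. London Math. Soc. 83 (2011).
3. L. Bessières, G. Besson, G. Courtois, S. Gallot, *Differentiable rigidity under Ricci curvature lower bound*, Duke Math. J. 161 (2012).
4. A. Borel, *Stable real cohomology of arithmetic groups*, Ann. Sci. ENS 7 (1974).
5. A. Borel, *Cohomologie de $\mathrm{SL}_n$ et valeurs de fonctions zêta aux points entiers*, Ann. Scuola Norm. Sup. Pisa 4 (1977).
6. A. Borel, J. Yang, *The rank conjecture for number fields*, Math. Res. Lett. 1 (1994).
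7. R. Charney, M. Davis, *Strict hyperbolization*, Topology 34 (1995).
8. V. Emery, *On volumes of quasi-arithmetic hyperbolic lattices*, arXiv:1603.07349.
9. V. Emery, O. Mila, *Hyperbolic manifolds and pseudo-arithmeticity*, arXiv:1810.12837.
10. A. Gaifullin, *The manifold of isospectral symmetric tridiagonal matrices and realization of cycles by aspherical manifolds*, Proc. Steklov Inst. Math. 263 (2008).
11. A. Gaifullin, *Universal realisators for homology classes*, Geom. Topol. 17 (2013).
12. W. Goldman, *Conformally flat manifolds with nilpotent holonomy and the uniformization problem for 3-manifolds*, Trans. AMS 278 (1983).
13. A. Goncharov, *Volumes of hyperbolic manifolds and mixed Tate motives*, J. AMS 12 (1999).
14. R. Greene, H. Wu, *$C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions*, Ann. Sci. ENS 12 (1979).
15. F. Guéritaud, F. Kassel, *Maximally stretched laminations on geometrically finite hyperbolic manifolds*, Geom. Topol. 21 (2017).
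16. A. Huber, J. Wildeshaus, *Classical motivic polylogarithm according to Beilinson and Deligne*, Doc. Math. 3 (1998).
17. F. Kassel, *Proper actions on corank-one reductive homogeneous spaces*, J. Lie Theory 18 (2008).
18. D. Kazhdan, G. Margulis, *A proof of Selberg's hypothesis*, Mat. Sb. 75 (1968).
19. N. Kuiper, *On compact conformally Euclidean spaces of dimension $>2$*, Ann. of Math. 52 (1950).
20. R. Kulkarni, U. Pinkall, *A canonical metric for Möbius structures and its applications*, Math. Z. 216 (1994).
21. L. Lai, J. Li, *A partial result towards the Chowla–Milnor conjecture*, preprint, 2025.
22. G. Lakeland, C. Leininger, *Strict contractions and exotic $\mathrm{SO}_0(d,1)$ quotients*, J. London Math. Soc. 96 (2017).
23. M. Laurent, *Sur quelques résultats récents de transcendance*, Astérisque 198–200 (1991).
24. A. Minasyan, *Separable subsets of GFERF negatively curved groups*, J. Algebra 304 (2006).
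25. J. Neukirch, *The Beilinson conjecture for algebraic number fields*, in *Beilinson's conjectures on special values of L-functions*, Academic Press, 1988.
26. Yu. Reshetnyak, *Liouville's theorem on conformal mappings for minimal regularity assumptions*, Siberian Math. J. 8 (1967).
27. F. Salein, *Variétés anti-de Sitter de dimension 3 exotiques*, Ann. Inst. Fourier 50 (2000).
28. H. Sun, *Virtual domination of 3-manifolds*, Geom. Topol. 19 (2015).
29. N. Tholozan, *The volume of complete anti-de Sitter 3-manifolds*, J. Lie Theory 28 (2018).
30. N. Tholozan, *Volume and non-existence of compact Clifford–Klein forms*, arXiv:1511.09448.
31. *Dimension and irrationality in Chowla–Milnor spaces*, arXiv:2612.44802.
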